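\documentclass[11pt,a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Non-Collision Singularities of Positive Measure in Nearly Newtonian n-Body Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that almost sure global existence can fail for arbitrarily small perturbations of the Newtonian pair potentials. For each $\beta<1$ and all large $n$, we construct masses and smooth time-independent pair potentials on $\R^3\setminus\{0\}$ for which a set of initial conditions of positive Lebesgue measure escapes to infinity in finite time without collision. The potentials are exactly Newtonian up to an arbitrarily large distance, differ from the Newtonian ones arbitrarily little in $C^{1,\beta}$, and decay at infinity. The proof realises volume-preserving linear maps by weak pair forces, outside sets of small measure. It uses them to keep an ensemble of orbits close to a branching family of self-similar motions. The question for the unperturbed potential remains open.
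\end{abstract}

\section{Introduction}

Do Newton's equations determine the motion of $n$ point masses for all time, at least for almost every initial condition? This question heads Simon's list of problems in mathematical physics \cite{Si}. We study it in $\R^3$ for the Hamiltonian
\begin{equation}\label{eq:H}
H=\sum_i\frac{|p_i|^2}{2m_i}+\sum_{i<j}V_{ij}(q_i-q_j),\qquad V_{ij}(x)=-\frac{m_im_j}{|x|}+U_{ij}(x),
\end{equation}
with smooth $U_{ij}$. A solution with finite escape time $T^+$ has a \emph{collision singularity} if $q(t)$ converges as $t\uparrow T^+$, and a \emph{non-collision singularity} otherwise.

Both kinds occur when $U_{ij}=0$. Mather and McGehee \cite{MM} found collinear solutions that become unbounded in finite time after infinitely many regularised collisions. Collision-free examples are due to Xia \cite{Xia}, Gerver \cite{Ge1} and Xue \cite{Xue}, among others.

The known results on the measure of the singular set all say that it is zero. Saari proved this for collisions \cite{Sa1}, and Fleischer and Knauf extended his theorem to a wide class of admissible pair potentials \cite{FK}. Non-collision singularities are improbable for four bodies \cite{Sa2,Kn}. Recently, Duignan and Quaschner \cite{DQ} developed a theory of singular subsystems in which the rest of the system enters only through a bounded force, and proposed it as a route to the general problem. Quaschner \cite{Qu} then proved improbability for all $n$, provided that the unbounded subsystems have four particles each and distinct asymptotic axes.

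Thus it is natural to expect that improbability holds for every $n$ and does not depend on the fine structure of the weak forces between distant bodies. We show that this is false.

\begin{theorem}\label{thm:main}
For every $0<\beta<1$ there is $n_0$ such that, for each $n\ge n_0$, there are masses $m_1,\dots,m_n>0$ with the following property. For every $\varepsilon>0$ there are $U_{ij}\in C^\infty(\R^3)$ such that:
\begin{enumerate}[(i)]
\item $U_{ij}(x)=0$ for $|x|\le 1/\varepsilon$, $\|U_{ij}\|_{C^{1,\beta}(\R^3)}\le\varepsilon$, and $U_{ij}$ and $\nabla U_{ij}$ tend to zero at infinity;
\item the initial conditions of \eqref{eq:H} with $T^+<\infty$ and $|q(t)|\to\infty$ as $t\uparrow T^+$ form a set of positive Lebesgue measure in $\R^{6n}$.
\end{enumerate}
\end{theorem}

These potentials are admissible in the sense of \cite{FK}, so the theorem of Fleischer and Knauf does not extend from collisions to all singularities. The corresponding Schr\"odinger operators are self-adjoint \cite{Kato}, so the quantum dynamics is complete while the classical dynamics loses mass. Moreover, every orbit solves Newton's equations with small bounded external forces, as in \cite{DQ}. Hence Liouville's theorem, conservation of energy and momentum, the exact law at short range, and smallness of the forces at long range do not together imply improbability.

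Theorem~\ref{thm:main} does not settle Simon's problem for $U_{ij}=0$. Our perturbations are not central, and we have no uniform bound on their second derivatives.

The starting point is a self-similar motion in which two light messengers extract energy from two binaries and pass it to many pairs of receding bodies. The shuttle mechanism goes back to \cite{MM}, and the exchange of energy between light bodies near a heavy one is in the spirit of \cite{Ge2}. The collisions need ever more accurate aiming, so a set of fixed volume cannot follow one such motion indefinitely. However, each receding pair can be rotated independently, and the number of distinguishable angles grows as the system expands. We repeatedly cut the ensemble in two and send the halves to slightly different angles. With enough pairs, this pays for all of the aiming.

The accounting is that of a Maxwell demon with a growing memory \cite{Be}. Removing thin strips to evade the constraints on Hamiltonian maps and on gradients is an idea of Katok \cite{Katok} and Alberti \cite{Al}; see \cite{KPS} for related results on mechanical systems with time-dependent controls. Here everything must be done by weak, autonomous pair forces.

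Section~\ref{sec:setup} describes the self-similar motion, and Section~\ref{sec:exact} turns it into exact solutions. Section~\ref{sec:linear} constructs the potentials that act on an ensemble. Section~\ref{sec:proof} proves the theorem.

\section{Set-up and Notation}\label{sec:setup}

\subsection{The n-body problem with finite range}

Fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. The \textbf{truncated system} has pair potentials $-m_im_j\chi(|x|)/|x|$. We shall add smooth pair potentials $W_{ij}$ that vanish on the unit ball, are bounded in $C^{1,\beta}$, and tend to zero at infinity with their gradients. It suffices to obtain (ii) for one such system. Indeed, the scaling $q(t)\mapsto sq(s^{-3/2}t)$ replaces $U_{ij}(x)$ by $s^{-1}U_{ij}(x/s)$, which satisfies (i) for large $s$.

We use two known results.
\begin{enumerate}[(A)]
\item Near a binary collision, with smooth forces from the other bodies, the equations become smooth in Kustaanheimo--Stiefel variables \cite{KS}. The resulting transition maps between collision-free states are smooth and symplectic.
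\item If the $V_{ij}$ are $C^2$ on $\R^3\setminus\{0\}$, Newtonian near $0$, and tend to zero at infinity, then the initial conditions with a collision singularity have measure zero. This is a special case of the main theorem of \cite{FK}.
\end{enumerate}
We continue solutions through binary collisions by (A). At the very end, we use (B) to discard the orbits that actually collide.

Until Section~\ref{sec:proof}, let $M\ge3$ be any integer, and let $\iota\le10^{-2}$, $\gamma\le10^{-3}$ and $\delta_0\le\gamma\iota/10$ be any positive numbers. Time will be divided into cycles, and the construction starts in a sufficiently late cycle. Constants in $O(\cdot)$, $\lesssim$ and $\asymp$ may depend on all fixed parameters, but not on the cycle or the orbit. An \textbf{absolute} exponent depends on no parameter.

\subsection{The Ideal Motion}

For $n\ge 2M+10$, the bodies are:
\begin{itemize}
\item two \textbf{messengers} of mass $\mu$;
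\item two \textbf{binaries}, each with a core of mass $1-2\mu$ and a satellite of mass $2\mu$;
\item $M$ \textbf{units}, each consisting of two bodies $S_j^\pm$ of mass $m\mu$;
\item slow bodies of mass $1$: a \textbf{clock} of two bodies with velocities $\pm u_*$, a \textbf{helper} with velocity $u_*$, an \textbf{anchor} at rest, and $n-2M-10$ spectators at rest.
\end{itemize}
Here $|u_*|=1$. Choose unit vectors $u_0,\dots,u_M$, any three of which are linearly independent. The binaries move on the line $\R u_0$, and unit $j$ moves on $\R u_j$. The slow bodies are placed at distance at least $10$ from these lines and from each other.

In the \textbf{ideal motion}, binaries are points, encounters are instantaneous, and all other motion is free. The fast bodies are symmetric under $q\mapsto-q$. For small $\nu>0$ put
\[
K=1+\nu,\qquad \vartheta=K^{-\delta_0},\qquad \lambda=K\vartheta,\qquad t_k=-\vartheta^k/(1-\vartheta).
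\]
\textbf{Cycle} $k$ is the interval $[t_k,t_{k+1}]$, and its \textbf{active} unit is $j\equiv k \pmod M$. Its scales of speed, time and length are
\[
R=K^k,\qquad \tau=R^{-\delta_0},\qquad L=R\tau .
\]
We shall also use the small lengths
\[
\epsilon_*=R^{-\gamma}\ \ll\ \rho=\epsilon_*^{1-\iota}\ \ll\ \sigma=\epsilon_*^{1-2\iota}.
\]
Note that $\tau^{-10}\le\epsilon_*^{-\iota}$.

Every cycle is a rescaled copy of cycle $0$, which has four legs. A messenger leaves its binary at distance $r_B$ and runs to the origin with speed $1$. It meets the other messenger there, turns onto the line of the active unit, and reaches that unit at distance $r_S$. It bounces back to the origin with speed $v_A$, raising the speed of the unit from $K^{-M}v_S$ to $v_S$. Finally, it turns back onto $\R u_0$ and catches its binary, which has speed $v_B$, at distance $\lambda r_B$.

Define
\begin{gather*}
v_S=\nu^2,\qquad v_A=1-v_S(1+K^{-M}),\qquad m=\frac{1+v_A}{v_S(1-K^{-M})},\\
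r_B+r_S+\frac{r_S+\lambda r_B}{v_A}=1,\qquad (\lambda^M-1)r_S=v_S(1-\vartheta^M)(|t_0|-r_B-r_S),\\
v_B=(\lambda-1)r_B,\qquad \mu=\frac{\nu v_B}{K+v_A},\qquad
E=\frac12\Big(1+\frac{v_B^2}{\mu}+mv_S^2\sum_{i=1}^MK^{-2i}\Big).
\end{gather*}
The first line makes the bounce elastic. The second is a linear system for $r_B,r_S$, which gives the cycle the right length and puts the unit in place for its next bounce. The third puts the binary in place and conserves momentum when the messenger hits it. Energy is also conserved if each binary has internal energy $-\mu ER^2$, because the fast bodies then have total energy zero throughout. As $\nu\to0$, all these numbers are positive and
\begin{equation}\label{eq:limits}
r_B\to\tfrac12,\qquad r_S,\,v_B,\,\mu\to0,\qquad v_A\to1,\qquad E\to E_0:=1-\delta_0/2 .
\end{equation}
We fix $\nu$ so small that $K^M\le2$ and Lemma~\ref{lem:engine} below applies.

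\subsection{Labels and some Coordinates}

Choose unit vectors $n_j\perp u_j$, and let $u_j(a)$ be $u_j$ rotated by the angle $a$ about $n_j$. Replacing each $u_j$, $j\ge1$, by $u_j(a_j)$ gives another ideal motion. We call $a_j$ the \textbf{label} of unit $j$. Labels will stay in an arbitrarily small neighbourhood of $0$.

Write $v_j$ for the current speed of unit $j$. We choose the $n_j$ and $u_*$ so that:
\begin{itemize}
\item $n_1,n_2,n_3$ are independent, $n_j\cdot u_0\ne0$ and $n_j\cdot u_*\ne0$;
\item $u_i'(0)$, $u_j'(0)$ and $v_iu_i\pm v_ju_j$ are independent for $i\ne j$.
\end{itemize}
Only finitely many ratios $v_i/v_j$ occur, and each condition fails only on a proper analytic subset, so a generic choice works.

\begin{definition}
The middle third of a leg is its \textbf{window}. In the first and fourth windows, a pair of bodies is \textbf{usable} if one of them belongs to a unit. In the second and third windows, the pairs formed by a messenger and the helper are usable. The \textbf{labels of the pair} are those on which its ideal relative position $x(t,a)$ depends in that window.
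\end{definition}

The relative position of a usable pair determines both the time and these labels.

\begin{lemma}\label{lem:sep}
There is $c>0$ such that, for a pair that is usable at time $t$,
\begin{align*}
|x(t,a)-x(t',a')|&\ge c\,(R|t-t'|+L|a-a'|)&&\text{if }|t-t'|\le c\tau,\\
|x(t,a)-x(t',a')|&\ge c\,|t-t'|&&\text{for all }t'.
\end{align*}
In the first line, $|a-a'|$ refers to the labels of the pair.
\end{lemma}

\begin{proof}
Near $t$, the derivative of $x$ with respect to $(Rt,La)$ is almost constant, and it is uniformly injective by the choices above. This gives the first line.

Let $|t-t'|\ge c\tau$. Suppose first that the pair consists of $S_j^\pm$ and a fast body lying on line $i\ne j$ at time $t$. If that body lies on line $i$ at time $t'$ too, apply a functional that vanishes on this line and equals $1$ on $u_j(a_j')$. Since $S_j^\pm$ recedes monotonically, the distance is $\gtrsim L$. If the body lies on another line $i'$ at time $t'$, then $x(t',a')$ is in the span of lines $j$ and $i'$, from which $x(t,a)$ has distance $\gtrsim L$. If the second body is slow or is $S_j^\mp$, compare the lengths of the two vectors.

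Finally, consider a messenger on line $j$ and the helper. If the messenger is on another line at time $t'$, the distance is again $\gtrsim L$. Otherwise the difference has $n_j$-component $\pm(t-t')\,n_j\cdot u_*$.
\end{proof}

We shall follow an ensemble of orbits carrying a probability measure. At each time, each orbit has labels from a finite set, and it is compared with an exact \textbf{nominal} solution $\bar q(t)$ close to the ideal motion with those labels.

\begin{definition}[Deviation coordinates]
For a free body, write $q_i(t)-\bar q_i(t)=\xi_i(t)=\xi_{i,0}+t\xi_{i,1}$. For a unit, write instead
\[
\xi_{S_j^\pm}(t)=c(t)\pm\ell(t)u_j(a_j)\pm y(t),\qquad y=y^1u_j'(a_j)+y^2n_j .
\]
Its twelve coordinates are the coefficients $c_0,c_1,\ell_0,\ell_1,y_0,y_1$ of these affine functions. The clock has analogous coordinates, with $u_*$ in place of $u_j(a_j)$.

Near the start of each first window, we fix an interval of length $R^{-4}$ centred at an apocentre time of the nominal binaries, and call it a \textbf{station}. The coordinates of an isolated binary are the deviations of positions and velocities that its Kepler motion has at the centre of the latest station. We denote any collection of these coordinates by $z$.
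\end{definition}

These coordinates are constant between encounters unless an added potential acts. A potential added to a usable pair may depend on the labels of that pair only. For now, we suppose that each added potential acts only during its own time interval, and only on orbits with the labels for which it was built. Lemma~\ref{lem:auto} will show that this happens by itself in the autonomous system.

\section{Exact solutions near the ideal motion}\label{sec:exact}

\subsection{Preliminary Lemmas}

The first lemma steers a pair along a prescribed curve. Given a relative motion $x(t)$ with velocity close to $w$, define $s(X)$ by $w\cdot x(s(X))=w\cdot X$. We write $m_r$ for the reduced mass of the pair.

\begin{lemma}\label{lem:channel}
Let $\bar x$ be a free relative motion with velocity $w$, where $|w|\asymp R$. Let $I$ have length $\asymp\tau$, and let $\rho\le r\lesssim\sigma$. Suppose that the smooth curve $x$ equals $\bar x$ before $I$ and is free with speed $|w|$ after $I$. Suppose also that on $I$ the $k$-th derivatives of $x-\bar x$ and of $|\dot x|^2-|w|^2$ are $O(r\tau^{-k})$ and $O(r^2\tau^{-k-2})$, respectively.

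Then $x$ is a solution for a smooth potential $W$ supported within $r$ of $x(I)$, with $|D^kW|\lesssim r^{2-k}\tau^{-2}$ for $k\le2$. Deviations from $x$ of size $o(r)$ are preserved up to a relative error $O(R^{-1})$.
\end{lemma}

\begin{proof}
With $s=s(X)$, put
\[
W(X)=m_r\,\chi\big(|X-x(s)|/r\big)\Big[\tfrac12\big(|w|^2-|\dot x(s)|^2\big)-\ddot x(s)\cdot(X-x(s))\Big].
\]
The bounds follow from $|\nabla s|\lesssim R^{-1}$. Where the cut-off equals $1$,
\[
-\nabla W/m_r=\ddot x(s)+\big(\dddot x(s)\cdot(X-x(s))\big)\nabla s .
\]
Hence $x$ is a solution, and $D^2W$ and $D^3W$ are $O(R^{-1})$ there.
\end{proof}

In particular, take $r=\rho$ and $x=\bar x+\psi(t)b$, where $\psi$ rises from $0$ to $1$ on $I$. The hypotheses hold if $|b|\le R^{-3/2}$, or if $b\perp w$ and $|b|\le\rho$. We call this a \textbf{translation} of the pair.

The second lemma supplies the energy. It concerns a core, a satellite and a messenger on a line, in this order, with the cut-off $\chi(|x|/\varrho)$.

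\begin{lemma}\label{lem:engine}
There is a neighbourhood of $(-E_0,-E_0,\frac12-E_0)$ such that the following holds for all $(h^-,h^+,h)$ in it, all small $\mu$ and all large $\varrho$. There is a regularised collinear solution with internal energy $\mu h$ in which the messenger comes from infinity, hits the satellite at time $0$, and returns to infinity. The binary has energy $\mu h^-$ before the encounter and $\mu h^+$ after it.

Uniformly in these parameters, the binary stays bounded, the messenger has distance $\gtrsim|t|$ from the satellite, and their collision occurs at distance $\asymp1$ from the core.
\end{lemma}

\begin{proof}
Let $d$ be the distance between the two light bodies. Parametrise solutions by data at their collision: the distance $r$ from the core, the velocity $v$ of their centre of mass relative to the core, and $w>0$ with $w^2=\lim(\dot d^2-6\mu/d)$.

In the formal limit $\mu=0$, $\varrho=\infty$, both bodies follow radial Kepler orbits. For $t\to0^\pm$ the satellite has velocity $v\mp w/3$ and the messenger has velocity $v\pm2w/3$. Thus
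\begin{equation}\label{eq:h}
h^\pm=(v\mp w/3)^2-2/r,\qquad h=\tfrac32v^2+\tfrac13w^2-3/r .
\end{equation}
The point $v=0$, $1/r=(1+4E_0)/6$, $w^2=3(1+E_0)$ is mapped to $(-E_0,-E_0,\frac12-E_0)$. The map is a local diffeomorphism there. Indeed, $h^--h^+=4vw/3$, and $(\frac12(h^++h^-),h)$ has Jacobian $1/3$ with respect to $(w^2,1/r)$. Near this point the satellite is bound and the messenger has positive energy. They do not meet again, since at equal distance from the core the messenger is the faster one.

We claim that the true energies converge to \eqref{eq:h}, uniformly near this point. By reversibility, consider $t>0$. For small $t$ we have $\ddot d=-3\mu d^{-2}+O(d)$, so $\dot d^2=w^2+6\mu/d+O(d^2)$. At a small fixed time $s_1$, the state therefore differs from the limit motion by $O(s_1^2)+o(1)$. On a fixed interval $[s_1,s_2]$ the light bodies stay apart, and after regularising the binary the perturbation is regular.

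For $t\ge s_2$, suppose that $d\gtrsim t$ and that the energy of the binary, divided by $\mu$, is close to $h^+$. Then the messenger has acceleration $O(t^{-2})$ relative to the centre of the binary, and this energy changes by $O(\mu t^{-2})$ per unit time. If $s_2$ is large, both suppositions persist for all time. Letting $s_1\to0$ proves the claim and the uniform bounds.

The true energies are continuous in $(r,v,w)$, because the interaction ends after a finite time. By Brouwer's degree they cover a fixed neighbourhood.
\end{proof}

\subsection{Passage through one Cycle}

\begin{proposition}\label{prop:passage}
Using translations among the messengers, the helper and the active unit, the nominal motion can be continued through every cycle as a regularised solution within $O(R^{-2}\log R)$ of the ideal motion. At each station, the units and slow bodies are in their ideal states, and the states of the messengers and binaries do not depend on the labels.

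Let $z$ be the deviation of the messengers, binaries, helper and active unit before the first translation. There is an absolute $C_1$ such that, if $|z|\le R^{-C_1}$, these bodies stay within $R^{-1}$ of the ideal motion and their deviation at the next station is
\[
Jz+O(R^{C_1}|z|^2),\qquad \det J=1,\qquad \|J^{\pm1}\|\le R^{C_1}.
\]
The matrix $J$ depends on no label except that of the active unit.
\end{proposition}

\begin{proof}
\emph{The encounters.} Measure lengths in units of $R^{-2}$ and times in units of $R^{-3}$. The velocities are then those of cycle $0$, and the range is $\varrho=R^2$. For each encounter we choose an exact solution with the ideal incoming and outgoing velocities.

At the origin this is possible by the intermediate value theorem. Indeed, the Kepler deflection takes all values in $(0,\pi)$, and the truncated deflection converges to it locally uniformly in the impact parameter. At the unit we use the head-on solution. At the binary we use Lemma~\ref{lem:engine} with $h^-=-E$, $h^+=-K^2E$ and the ideal value of $h$, as \eqref{eq:limits} allows. The conservation laws then give the ideal velocities.

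In each case the separating bodies have acceleration $O(t^{-2})$ for a time $O(R^2)$. Their free lines are thus displaced from the ideal ones by $O(R^{-2}\log R)$ in the original units.

\emph{Matching.} Place the bounce so that the unit arrives on its ideal line. Suppose inductively that the centre of the binary is displaced by $O(R^{-2})$ along $u_0$. We may shift the three-body solution along $u_0$, and by $\Delta t$ in time. Matching the incoming centre determines the first shift. Matching the phase restricts $\Delta t$ to a coset of the period, which is $O(R^{-3})$. The outgoing centre is then displaced by $O(R^{-2}\log R)-\nu v_BR\,\Delta t$. A suitable $\Delta t=O(R^{-3}\log R)$ makes this at most $\nu v_BR$ times the period, which closes the induction.

In each window the messengers must now be moved by opposite vectors of size $O(R^{-2}\log R)$. We translate them in turn against one partner, whose two recoils cancel. The partner is $S_j^+$ in the first and fourth windows, and the helper in the others. In all cases $a_j$ is a label of the pair. A translation of $(S_j^+,S_j^-)$ in the fourth window returns the unit to its ideal state.

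\emph{Derivatives.} The passage is symplectic, so $\det J=1$. Return to the rescaled units. A bounded time interval around each encounter contributes a map with bounded derivatives, by compactness and (A). In the tails of a two-body encounter, the variational equation is $\ddot\xi=O(|t|^{-3})\xi$, and its solutions grow at most linearly.

In the tails of the three-body encounter, use the return map between successive apocentres of the binary, which is smooth by (A). At the $i$-th return, let $P_i$ be the size of the variation of the time and of the outer position. Let $Q_i$ be that of the outer velocity and of the state of the binary. The unperturbed return map fixes the latter two, so
\[
P_{i+1}\le(1+Ci^{-3})P_i+CQ_i,\qquad Q_{i+1}\le(1+Ci^{-2})Q_i+Ci^{-3}P_i .
\]
Put $B_i=P_1+\max_{l\le i}Q_l$. Then $P_i\lesssim iB_i$, and hence $B_{i+1}\le(1+O(i^{-2}))B_i$. The growth is again linear. The determinants of these steps are $1+O(i^{-2})$, so the inverses grow polynomially too. The isolated binary, which makes $O(R^3)$ returns, is a special case.

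The passage is therefore a composition of $O(R^3)$ maps with polynomially bounded second derivatives. Along the nominal motion, all partial products of their first derivatives are polynomially bounded. All exponents are absolute. Taylor's formula and induction along the composition give the assertion.
\end{proof}

\section{Realisation of linear maps by pair potentials}\label{sec:linear}

This section provides two tools, both used in the first window. One applies an almost arbitrary matrix of determinant one to the deviations. The other cuts the ensemble in two and records the result in a label.

\subsection{Linear Operations}

A \textbf{free group} consists of at most four units and possibly the clock. It is acted on during an interval of length $\asymp\tau$. A \textbf{station group} consists of two units, the messengers, the binaries, the helper and the clock. It is acted on during the middle third of a station.

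Identify the space $Z$ of deviation coordinates of a group with the Jacobi fields along its nominal motion. Let $\cN\subset Z$ consist of the fields
\[
\xi_i(t)=c_0+tc_1+(\alpha_0+t\alpha_1)\,\dot{\bar q}_i(t),
\]
where $\alpha_1=0$ for a station group. Our forces will not detect these fields, and they will conserve the dual quantities.

We therefore give three distinct members of the group special roles. The \textbf{hub} and the \textbf{sink} are units. The \textbf{reference} is the clock if it is present, and a unit otherwise. The \textbf{target coordinates} $z_T$ are those outside the sink and the reference. In a station group they also include the five clock coordinates $y_0,y_1,\ell_1$.

Let $\Pi z\in\cN$ agree with $z$ in the coordinates $c_0,c_1,\ell_0$ of the reference, and in a free group also in $\ell_1$. For a target vector $\Delta$, let $\Sigma\Delta$ be the vector in the coordinates $c_0,c_1,\ell_1$ of the sink, and in a free group also $\ell_0$, for which $\Delta+\Sigma\Delta$ is symplectically orthogonal to $\cN$. In a free group, this says that the sums over the units of
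\begin{equation}\label{eq:sums}
c_0,\qquad c_1,\qquad v_j\ell_0,\qquad v_j\ell_1
\end{equation}
are conserved. The matrices $\Pi$ and $\Sigma$ do not depend on the labels. Their norms are $O(1)$ if the clock is absent. After enlarging $C_1$, they are at most $R^{C_1}$ in all cases.

\begin{proposition}\label{prop:op}
There is an absolute $C_0\ge1$ with the following property. Let $\Lambda\ge\tau^{-1}$, and let $\Lambda\ge R$ if the group contains the clock. Let $A$ be a matrix on the target coordinates with $\det A=1$ and $\|A\|\le\Lambda$, which may depend on the label of the hub. Suppose that $|z|\le\epsilon\le\Lambda^{-3C_0}$ on the ensemble.

Then there are potentials on usable pairs whose effect, after discarding measure at most $1/\Lambda$ and up to an error $\epsilon/\Lambda$, is
\begin{equation}\label{eq:op}
z\longmapsto z+\Delta+\Sigma\Delta,\qquad \Delta=(A-\Id)(z-\Pi z)_T .
\end{equation}
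They satisfy $\|W\|_{C^1}\le\Lambda^{C_0}\epsilon$ and $\|W\|_{C^2}\le\Lambda^{C_0}$. Their supports and the orbits stay within $\Lambda^{C_0}\epsilon$ of the nominal curves. For given labels, the potentials act in the middle thirds of disjoint time intervals of length at least $\Lambda^{-C_0}$.
\end{proposition}

Call a quantity \textbf{moderate} if it is bounded by an absolute power of $\Lambda$, and \textbf{moderately small} if its reciprocal is moderate. The proof makes an absolutely bounded number of successive choices of such quantities.

Consider a usable pair with nominal relative velocity $w$ at time $t$, and a linear map $B$ of $w^\perp$. The corresponding \textbf{gate} is the linear map of $Z$ given by equal and opposite impulses at time $t$ that change the relative velocity by $B\xi^\perp(t)$. Here $\xi^\perp$ is the relative deviation projected onto $w^\perp$. The matrix $B$ need not be symmetric, so a gate need not be symplectic.

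\begin{lemma}\label{lem:gate}
Let $B$ and $Q$ be moderate. There is a moderately small $h$, which may be decreased further, such that the following holds once $\epsilon$ is below a suitable moderately small bound. On an ensemble with $|z|\le\epsilon$, a pair potential acting in the middle third of $[t,t+h]$ produces the gate with error $\epsilon/Q$, outside measure $1/Q$. The quantities $\|W\|_{C^1}/\epsilon$ and $\|W\|_{C^2}$ are moderate.
\end{lemma}

\begin{proof}
Let $x$ be the nominal relative motion. Put $s=s(X)$ and $\eta(X)=X-x(s)\in w^\perp$. Let $\Gamma\ge1$ be a moderate bound for $B$, for $\ddot x$, and for the derivative of the force inside a binary.

Take a square grid in $w^\perp$ of mesh $\theta\epsilon$, where $\theta$ is small. For each square with centre $\eta_i=O(\epsilon)$, take a cut-off $\chi_i$ supported in the square and equal to $1$ at distance more than $\theta^2\epsilon$ from its boundary. Let $g\ge0$ be a standard bump of integral $1$ in the middle third of $[t,t+h]$. Define
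\[
W(X)=-m_r\,g(s)\,\phi(\eta(X)),\qquad \phi(\eta)=\sum_i\chi_i(\eta)\,(B\eta_i)\cdot(\eta-\eta_i).
\]
Then $|D^k\phi|\lesssim\Gamma\theta^{-3}\epsilon^{2-k}$ for $k\le2$. Since $|\nabla s|\lesssim1$, this gives the bounds on $W$.

Discard the orbits for which $\eta$ is within $2\theta^2\epsilon$ of a grid line at time $t$. Averaging over translates of the grid shows that, for some translate, they have measure $O(\theta)$. As long as a remaining orbit has $\chi_i=1$, its added acceleration is
\[
g(s)\big(B\eta_i+O(\Gamma^2h\epsilon)\big)+O(\Gamma\epsilon^2h^{-2}).
\]
If $\Gamma h$ is small and $\epsilon\le h$, its velocity deviation stays $O(\Gamma\epsilon)$. So $\eta$ moves by $O(\Gamma h\epsilon)$, and $\chi_i=1$ persists provided $\Gamma h\ll\theta^2$. Moreover, $s$ differs from the true time by $O(\epsilon)$, and $\eta_i=\xi^\perp(t)+O(\theta\epsilon)$. The result therefore differs from the gate by a moderate multiple of $(\theta+h+\epsilon/h)\epsilon$. Choose $\theta$, then $h$, then the bound on $\epsilon$.
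\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:op}]
Call a linear map of moderate norm \emph{realisable} if, for each moderate $Q$ and in each subinterval of length $1/Q$, it is within $1/Q$ of a time-ordered product of gates. We require the number of gates to be absolutely bounded, their matrices to be moderate, and the gaps between their times to be at least moderately small. A bounded product of realisable maps is realisable, by subdividing the interval.

By Lemma~\ref{lem:gate}, it suffices to show that \eqref{eq:op} is realisable. We use the following consequence of Gaussian elimination with pivoting. In bounded dimension, a moderate matrix of determinant one is a bounded product of elementary matrices with moderate entries.

\emph{Step 1: the hub.} Let $Y\cong\R^4$ be the space of the coordinates $y_0,y_1$ of the hub. Apply gates to the hub pair at times $t_i$ with equal spacing $h$. A gate with matrix $B$ maps $(y(t_i),y(t_{i-1}))$ to $(y(t_{i+1}),y(t_i))$ by the matrix
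\[
T(F)=\begin{pmatrix}F&-\Id\\ \Id&0\end{pmatrix},\qquad F=2\,\Id+hB,
\]
and it changes no coordinate outside $Y$. Now
\[
T(F)T(0)^3=\begin{pmatrix}\Id&F\\0&\Id\end{pmatrix},\qquad T(0)^3T(F)=\begin{pmatrix}\Id&0\\-F&\Id\end{pmatrix}.
\]
These matrices and their commutators include all elementary matrices. So words of one fixed length give every moderate element of $SL_4$. The changes from $(y_0,y_1)$ to the first and to the last pair of sampled values have equal determinants, and they are moderate together with their inverses. Hence every moderate element of $SL(Y)$ is realisable, with no error.

\emph{Step 2: coupling a body to the hub.} Write $Z=Y\oplus Z'$, where $Z'$ is the subspace on which the hub has $y=0$. This sum is symplectically orthogonal. For a functional $f$, let $f^\sharp$ be its Hamiltonian vector. Let $c,\ell,y$ refer to the hub, whose velocities are $\pm vu$. Put $\alpha(t)=\ell(t)/v$. For a body $i$ outside the hub, define
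\[
\zeta_i(t)=\xi_i(t)-c(t)-\alpha(t)\,\dot{\bar q}_i(t).
\]
If $b\perp w^\pm:=\dot{\bar q}_i(t)\mp vu$, then
\[
f_b:=b\cdot\big(\xi_i(t)-\xi_{S^\pm}(t)\big)=b\cdot\zeta_i(t)\mp b\cdot y(t).
\]
The gates of rank one on the pair $(i,S^\pm)$ are the maps $\Id+k\,f_{b'}^\sharp\otimes f_b$. Decompose
\[
f_b=f'+f_Y,\qquad f_{b'}^\sharp=e'+e_Y,\qquad\text{where}\quad f'=b\cdot\zeta_i(t),\quad e'=(b'\cdot\zeta_i(t))^\sharp .
\]
We have $f_Y(e_Y)=0$, because an impulse does not change positions at the same instant.

Choose $b$ to be a unit vector orthogonal to both $u$ and $\dot{\bar q}_i$, so that $|f_Y|\asymp1$. Given a unit functional $f_0\in Y^*$ and a large moderate $Q'$, there is a moderate $P\in SL(Y)$ with $f_YP^{-1}=Q'f_0$ and $|Pe_Y|\le|e_Y|/Q'$. Conjugating the gate with coefficient $k/Q'$ by $P$ gives
\[
\Id+k\,e'\otimes f_0
\]
up to $1/Q'$ times a moderate quantity independent of $Q'$. Exchanging the roles of $b$ and $b'$ gives $\Id+k\,e_0\otimes f'$ for any unit vector $e_0\in Y$. By Step 1, all of this fits into as short a moderately small interval around $t$ as we wish.

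For fixed $f_0$, or fixed $e_0$, these maps compose additively. The two planes $(w^\pm)^\perp$ span $\R^3$ with moderate coefficients, since the angle between them is $\gtrsim1$ for a fast body and $\gtrsim R^{-1}$ for a slow one. Moving a gate slightly in time changes it by a moderate multiple of the shift. We therefore obtain
\begin{equation}\label{eq:couple}
\Id+e_0\otimes f\qquad\text{and}\qquad\Id+f^\sharp\otimes f_0
\end{equation}
to any moderate accuracy, whenever $f$ is a moderate multiple of a component of $\zeta_i(t)$ and $t$ lies in the given subinterval. Finite differences give the same for $\dot\zeta_i(t)$ and $\ddot\zeta_i(t)$.

\emph{Step 3: the functionals obtained.} We claim that \eqref{eq:couple} is realisable for every moderate $f$ that vanishes on $Y$ and $\cN$. In a free group, the values $\zeta_i(t),\dot\zeta_i(t)$ are coordinates on $Z'/\cN$, which proves the claim.

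In a station group, let $\mathcal L$ be the Jacobi operator of a binary with nominal motion $\bar q_B$. It annihilates $\xi_B$, $c$ and $\dot{\bar q}_B$. Hence
\[
\mathcal L\zeta_B=-2\dot\alpha\,\ddot{\bar q}_B .
\]
Since $|\ddot{\bar q}_B|\asymp R^4$ on the station, $\dot\alpha$ is a moderate combination of $\zeta_B(t)$ and $\ddot\zeta_B(t)$. Together with all $\zeta_i(t),\dot\zeta_i(t)$, it gives coordinates on $Z'/\cN$. This change of coordinates and its inverse are moderate, so the claim follows.

Here $f$ is first written as a sum of terms, each involving the hub and one other unit, binary or body. This decomposition does not involve the labels. Each term then needs only gates that depend on the labels of their own pair. The same holds for $f^\sharp$, because the symplectic form has constant coefficients in our coordinates.

\emph{Step 4: conclusion.} For each target coordinate $i$ with basis vector $\hat e_i$, put
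\[
f_i(z)=(z-\Pi z)_i,\qquad e_i=\hat e_i+\Sigma\hat e_i .
\]
Then $f_i(e_l)=\delta_{il}$, and \eqref{eq:op} is the action of $A$ in this biorthogonal system. Four of the indices give the standard basis of $Y$ and its dual. For the others, $f_i$ vanishes on $Y$ and $\cN$, and $e_i$ is the Hamiltonian vector of a functional with the same property.

By Steps 1 and 3, the map $\Id+k\,e_i\otimes f_l$ with $i\ne l$ is realisable if one of the indices belongs to $Y$. The remaining elementary maps are commutators of these. This proves the proposition.
\end{proof}

\subsection{Splitting a Label}

\begin{lemma}\label{lem:split}
Let $\theta\asymp\sigma/L$, and suppose that the present labels of a unit are at least $10\theta$ apart. Suppose that its coordinates $y,\ell$ are $O(\epsilon)$, where $\epsilon\lesssim\epsilon_*$. There are a threshold $y_*\in[-\epsilon/10,\epsilon/10]$ and a potential on the pair $(S^+,S^-)$ with the following effect, outside measure $O(\tau^{1/2})$.

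The label $a$ becomes $a+\theta$ if $y_0^1>y_*$, and $a-\theta$ otherwise. The coordinates $c$ are unchanged, and $y,\ell$ change by $O(R^{-1/2}\epsilon)$. Moreover, $\|W\|_{C^1}\lesssim\sigma\tau^{-3}$ and $\|W\|_{C^2}\lesssim\sigma\tau^{-3}/\epsilon$.
\end{lemma}

\begin{proof}
Use half the separation of the pair as the variable $X$, so that the nominal motion is $r(t)u(a)$. Let $\psi$ increase from $0$ to $1$ in a time $\asymp\tau$, and put
\[
x_\pm(t)=r(t)\,u\big(a\pm\theta\psi(t)\big).
\]
Then $|\dot x_\pm|^2-\dot r^2=(r\theta\dot\psi)^2$. Lemma~\ref{lem:channel}, with radius $\theta\min r$, gives potentials $W_\pm$. They are supported within the angle $3\theta$ of $u(a)$, and they are mirror images in the plane $X\cdot u'(a)=0$.

Interpolate from $W_-$ to $W_+$ across the slab $|X\cdot u'(a)-y_*|\le\tau^{1/2}\epsilon$. In this slab, the symmetry gives $|W_+-W_-|\lesssim\epsilon\sigma\tau^{-2}$, and the stated norms follow.

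Discard the orbits with $|y_0^1-y_*|\le2\tau^{1/2}\epsilon$. By averaging, they have measure $O(\tau^{1/2})$ for some $y_*$. Consider a remaining orbit above the threshold. Its deviation from $x_+$ has $u'(a)$-component $y_0^1+O(\tau\epsilon)$, and $x_+\cdot u'(a)\ge0$. So it feels only $W_+$, and Lemma~\ref{lem:channel} applies. Orbits below the threshold follow $x_-$ in the same way. Finally, rotating the frame by $\theta$ changes the coordinates by $O(\theta\epsilon)$.
\end{proof}

\section{Application to non-collision singularities}\label{sec:proof}

Only a few units at a time can have deviations small enough for Proposition~\ref{prop:passage}. Also, Proposition~\ref{prop:op} is accurate only among bodies whose deviations have similar exponents. We therefore arrange the deviations on a ladder of sizes and move the units up and down it.

\subsection{Levels and Slots}

Fix
\[
\iota=\frac{1-\beta}{100},\qquad \delta=\frac{\iota}{C_0},\qquad \kappa=(1+\delta)^{1/5},\qquad \gamma=\frac{\kappa-1}{10},\qquad \delta_0=\frac{\gamma\delta}{10}.
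\]
Put $\gamma_l=\kappa^{p+2-l}\gamma$ for $0\le l\le p+2$, where $p\ge5$ is so large that
\begin{equation}\label{eq:p}
(\kappa-1)\gamma_4\ge10C_1 .
\end{equation}
The number $M\ge p+2$ will be fixed in \eqref{eq:M}, in terms of these constants only.

Choose $N$ with $10^8\le K^N\le2\cdot10^8$. An \textbf{epoch} runs from the end of a station to the end of the $N$-th station after it. With $R$ taken at the start of the epoch, put $\epsilon_l=R^{-\gamma_l}$. Thus
\[
\epsilon_0\ll\epsilon_1\ll\dots\ll\epsilon_{p+2}\asymp\epsilon_*,\qquad \epsilon_{l-1}=\epsilon_l^\kappa .
\]
Since $\gamma\le2\cdot10^{-4}$, the numbers $\epsilon_p$ and $\epsilon_{p+1}$ are multiplied by at least $0.99$ from one epoch to the next.

\begin{definition}
A \textbf{slot} is a list of twelve deviation coordinates carried by one of the units. Its carrier may change. There is one slot of each \textbf{level} $1,\dots,p-1$, there are $M-p$ slots of level $p$, and there is one \textbf{top slot} of level $p+1$. One slot of level $p$ is called the \textbf{buffer}. The coordinates of the messengers, binaries and helper have level $1$, and those of the clock have level $0$.
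\end{definition}

An error is \textbf{negligible} if it is $o(\epsilon_l)$ in each coordinate of level $l$.

\begin{lemma}\label{lem:moves}
Suppose that all coordinates of level $l$ are $O(\epsilon_l)$, except that those of the top slot need only be $o(\epsilon_{p+2})$. The following can be done with negligible errors, each at the cost of measure $O(\tau)$.
\begin{enumerate}[(i)]
\item Apply a bounded matrix of determinant one to two slots of equal or adjacent levels at most $p$. In particular, exchange their carriers.
\item Apply a bounded matrix of determinant one that preserves the sums \eqref{eq:sums} to the top slot and the buffer.
\item If the active unit carried the slot of level $1$ through a passage, restore at the next station the values that all coordinates had before the passage. Then apply a bounded diagonal matrix of determinant one to the coordinates of level $1$ and the clock coordinates $y_0,y_1,\ell_1$.
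\end{enumerate}
\end{lemma}

\begin{proof}
Each group below has a lowest level $l$, and its highest level is at most $l+3$. Apply Proposition~\ref{prop:op} with $\epsilon=\epsilon_{\min(l+4,p+2)}$ and $\Lambda=\epsilon^{-\delta}$. Its error is $\epsilon^{\kappa^5}\le\epsilon_l^\kappa=o(\epsilon_l)$. We have $\Lambda\gtrsim\tau^{-10}$, and \eqref{eq:p} gives $\Lambda\gtrsim R^{10C_1}$ if $l=0$. By \eqref{eq:p}, the ratios $\epsilon_1/\epsilon_0$, $\epsilon_2/\epsilon_1$ and $\epsilon_3/\epsilon_2$ are also $\gtrsim R^{10C_1}$.

For (i), let the hub be one of the two carriers. Take the reference one level below the lower slot, and the sink one level above the higher slot. The terms in \eqref{eq:op} containing $\Pi$ and $\Sigma$ are then negligible. The exchange of two copies of $\R^{12}$ has determinant one.

For (ii), take the reference at level $p-1$, and another slot of level $p$ as the sink. By hypothesis $\Sigma\Delta=0$.

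For (iii), use the station group with the formerly active unit as hub and the slot of level $2$ as sink. Let $A$ be $J^{-1}$, extended by the identity on the clock. At level $1$, the quadratic remainder and the term with $\Pi$ contribute $O(R^{2C_1}(\epsilon_1^2+\epsilon_0))=o(\epsilon_1)$. The sink changes by $O(R^{3C_1}\epsilon_1)=o(\epsilon_2)$. The same estimates hold when $A$ is multiplied by the diagonal matrix, because $\Pi z$ vanishes in the five clock coordinates.
\end{proof}

Suppose that unit $j$ carries the top slot and unit $j'$ carries the buffer. We exchange their roles by (ii), swapping the coordinates $c,y$ and setting
\begin{equation}\label{eq:top}
(\ell^{(j)},\ell^{(j')})\longmapsto\Big(\frac{v_{j'}}{v_j}\ell^{(j')},\ \frac{v_j}{v_{j'}}\ell^{(j)}\Big).
\end{equation}
Together with (i), this lets us give any slot to any unit in boundedly many operations.

\subsection{Contraction over one Epoch}

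The centre of the top slot needs separate treatment, because the centre of mass is conserved. Expand its coordinates $c_0,c_1$ in the basis $n_1,n_2,n_3$, and let $D$ be one of the six coefficients, belonging to $n_j$. We attach to $D$ an \textbf{account} $d$, which is a function of $a_j$ and is initially zero. It is the part of $D$ that has been recorded in the label but not yet passed on to the anchor.

In each epoch an amount $\pm\epsilon_{p+1}/2$ will be added to $d$. An amount added in an epoch of scale $R'$ will be removed in the first epoch of scale $R\ge (R')^{1+2\gamma}$. Summing a geometric series and using $\kappa=1+10\gamma$, we always have
\begin{equation}\label{eq:d}
|d|\lesssim\epsilon_{p+1}^{1/(1+2\gamma)}=o(\epsilon_{p+2}).
\end{equation}

Each unit will be split at most three times per epoch, with the angles $10^{-i}\sigma/L$, $i=1,2,3$, evaluated at the start of the epoch. Successive angles of one unit then decrease by a factor of at least $10$. Starting from $a_j=0$, the labels stay as small as we wish. Two labels whose signs first differ at a split of angle $\theta$ remain at least $\theta$ apart. Thus a label determines all of its signs, distinct labels are $\gtrsim\sigma/L$ apart, and Lemma~\ref{lem:split} always applies.

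\begin{proposition}\label{prop:epoch}
Suppose that at the start of an epoch every coordinate of level $l$ has modulus at most $\epsilon_l$, except that for the centre of the top slot we assume
\[
|D-d|\le\epsilon_{p+1}.
\]
Suppose also that the anchor has deviation at most $1/10$. After boundedly many operations, and after discarding measure $O(\tau^{1/2})$, the same bounds hold with the $\epsilon_l$ of the next epoch. The deviation of the anchor changes by $O(\rho)$.
\end{proposition}

\begin{proof}
In every cycle, we give the slot of level $1$ to the active unit, run the passage, and undo it at the next station by Lemma~\ref{lem:moves}(iii). Steps 2--4 below are carried out in this order in the first cycle, before its passage. The only exception is the last factor in Step 4, which is applied at the following station. Since the number of operations and the matrices acting on the slots are bounded, the total error is negligible.

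\emph{Step 1: the coordinates $\ell$ of the top slot.} The carrier of the top slot is never hit by a messenger. So the factors in \eqref{eq:top} telescope. Let $F$ be the speed of the carrier at the end of the epoch divided by that of the carrier at its start. Then
\[
2\le K^{N-M}\le F\le K^{N+M}\le4\cdot10^8 .
\]
Over the epoch, the coordinates $\ell$ of the top slot are divided by $F$, which is enough. Those of the buffer are multiplied by $F$, which Step 4 will compensate.

\emph{Step 2: recording the centre.} For each of the six numbers $D$, give the top slot to the corresponding unit $j$. Add $100D$ to its coordinate $y_0^1$ by Lemma~\ref{lem:moves}(ii), and subtract $100d$ by a translation. Split the label with $\epsilon=\epsilon_{p+1}$. Then undo the translation and the shear.

The sign $\pm$ of the split satisfies $\pm(D-d)\ge-\epsilon_{p+1}/50$. Add $\pm\epsilon_{p+1}/2$ to $d$. Now $|D-d|\le0.6\,\epsilon_{p+1}$.

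\emph{Step 3: passing the recorded amounts to the anchor.} Let $f(a_j)$ be an amount, added at scale $R'$, that is now due to be removed. Give the top slot to unit $j$. Labels with different values of $f$ differ by at least the angle $\theta'$ of the split that produced it, and
\[
L\theta'\gtrsim(R')^{2\gamma(1-\delta_0)-\gamma}\longrightarrow\infty .
\]
Hence, for any fixed $C$, the function $f$ extends to a smooth $\pi$-periodic function of the angle that is constant within $C/L$ of each label and satisfies $|f^{(k)}|\lesssim L^k\epsilon_*$.

Let $X$ be the position of $S_j^\pm$ minus the deviation of the anchor. Up to a constant vector, this is the relative position of these two bodies. Use cylindrical coordinates $(r,\varphi,\zeta)$ for $X$ about $n_j$. Let $s(r)$ be the time at which the ideal unit has distance $r$ from the origin. Let $\psi(t)$ pass, in a time $\asymp\tau$, from $0$ to the function $1$ or $t$, according as $D$ belongs to $c_0$ or $c_1$. For both pairs, add
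\[
W=m\mu\,f(\varphi)\,\ddot\psi(s(r))\,\zeta\,\chi(|\zeta|).
\]
Then $\|W\|_{C^2}\lesssim\epsilon_*\tau^{-2}$.

Along each orbit, $f$ is constant, $\chi=1$, and $s(r)=t+O(R^{-1})$. Both bodies of the unit are therefore displaced by $-f\psi(t)n_j$, up to an error $O(R^{-1/2})$ in their coordinates. We subtract $f$ from $d$, so $D-d$ changes negligibly. The recoil of the anchor is $O(\epsilon_*\tau^{-2})=O(\rho)$.

\emph{Step 4: the main contraction.} Split the carrier of each slot of level $p$, with $\epsilon=\epsilon_p$. According to the sign $\pm$ of the split, translate $y_0^1$ by $\mp\epsilon_p/2$. This reduces the bound on $M-p$ coordinates from $\epsilon_p$ to $\frac23\epsilon_p$.

Consider all coordinates that have a level, except $c,\ell$ of the top slot and $c_0,c_1,\ell_0$ of the clock. Apart from the coordinates $\ell$ of the buffer, it suffices to multiply each bound of level $p$ by $0.98$. For each remaining coordinate, the factor $10^{-9}(2\cdot10^8)^{-\gamma_0}$ suffices, and the number of these coordinates depends only on $p$. The product of all the required factors is thus at least $\Theta\cdot0.98^{12(M-p)}$, where $\Theta>0$ is independent of $M$ and $\nu$. Since $\frac23<0.98^{12}$, we can fix $M$ with
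\begin{equation}\label{eq:M}
(2/3)^{M-p}\le\Theta\cdot0.98^{12(M-p)} .
\end{equation}

Some bounded diagonal matrix of determinant one now turns the bounds that we have into those that we need. It is a product of diagonal matrices allowed by Lemma~\ref{lem:moves}. Indeed, (i) connects all slots of level at most $p$. Part (ii) connects the coordinates $y$ of the top slot with those of the buffer. Part (iii) connects the remaining coordinates with the slot of level $1$.

\emph{Step 5: symmetries.} The seven clock coordinates $c_0,c_1,\ell_0$ are still $O(\epsilon_0)$. At the end of the epoch, apply to each orbit a spatial translation, a Galilean boost and a time shift, all of size $O(\epsilon_0)$, that make them zero. The other clock coordinates change by $O(\epsilon_0^2)$. All remaining coordinates change by $O(R^4\epsilon_0)=o(\epsilon_1)$.
\end{proof}

\begin{remark}
There is no conflict with Liouville's theorem. Each split doubles the number of boxes containing the ensemble, while the volume of each box shrinks by a smaller factor. Many units are needed because the fast contraction at low levels has a cost independent of $M$, whereas every further unit gives a net gain.
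\end{remark}

\subsection{Proof of the Main Theorem}

Start in a late epoch, with all labels zero and with normalised Lebesgue measure on a small open box of initial conditions satisfying the hypotheses of Proposition~\ref{prop:epoch}. Iterate that proposition. The discarded measures and the recoils of the anchor are dominated by geometric series, whose sums are as small as we wish. Hence the induction continues for ever on a set of probability at least $\frac12$.

There are boundedly many operations in a cycle. We place them in short intervals separated by gaps $\asymp\tau$. Let $W_{ij}$ be the sum of all potentials constructed for the pair $(i,j)$, over all operations and all values of the labels of the pair.

\begin{lemma}\label{lem:auto}
The summands of $W_{ij}$ have disjoint supports. A surviving orbit meets such a support only during the time interval, and with the labels, for which it was built.
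\end{lemma}

\begin{proof}
The potentials involving the anchor lie in disjoint cylindrical shells. The receding unit crosses each shell only during the intended interval.

Consider any other operation. Its supports lie within $O(\sigma)$ of the ideal relative positions at the times $t$ of that operation. At any time $t'$, the pair is within $O(\sigma')$ of an ideal relative position, where $\sigma'$ is the value of $\sigma$ at that time. We have $\sigma=o(|t|)$ and $\sigma'=o(|t'|)$. If $|t-t'|\gtrsim\tau$, then $|t-t'|\gtrsim|t|+|t'|$, and the second estimate of Lemma~\ref{lem:sep} excludes a meeting. It also separates the supports of different operations.

It remains to consider times near the operation itself. For a split, different labels have disjoint sectors. For a translation or a linear operation, supports and orbits lie within $O(\rho)$ of the ideal curves, since $\Lambda^{C_0}\epsilon=\epsilon^{1-\iota}\lesssim\rho$. By the first estimate of Lemma~\ref{lem:sep}, curves with different labels are $\gtrsim\sigma\gg\rho$ apart.

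Finally, consider gates with the same labels. Their intervals have length at least $\epsilon^\iota$, while the deviations are at most $\epsilon^{1-\iota}$. Each is therefore met only in its own interval, as long as the nominal relative velocity is almost constant. This covers free pairs, and it covers pairs involving a binary during the station. Outside the station, the body of the unit has moved a distance $\gtrsim R^{-3}$ transversally to $u_0$ from its positions at the gates. The binary stays within $o(R^{-3})$ of $\R u_0$, so no gate is met then either.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $n_0=2M+10$. The supports created in a cycle are finite in number and lie at distance $\asymp L$ from the origin. So $W_{ij}$ is smooth and vanishes on the unit ball.

By Lemmas~\ref{lem:channel} and~\ref{lem:split}, Proposition~\ref{prop:op}, and Step 3 of the proof of Proposition~\ref{prop:epoch}, each summand satisfies
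\[
\|W\|_{C^1}\lesssim\epsilon^{1-3\iota},\qquad \|W\|_{C^2}\lesssim\epsilon^{-4\iota}
\]
for some $\epsilon\lesssim\epsilon_*$. For the splits we have used $\epsilon_p\gtrsim\epsilon_*^{1+\iota}$. Interpolation gives
\[
\|W\|_{C^{1,\beta}}\lesssim\epsilon^{(1-3\iota)(1-\beta)-4\iota}\lesssim\epsilon_*^{\iota}.
\]
As the supports are disjoint, $W_{ij}$ is bounded in $C^{1,\beta}$ and tends to zero at infinity with its gradient.

By Lemma~\ref{lem:auto}, during each epoch a surviving orbit is a regularised solution of the truncated system with the added potentials $W_{ij}$. This autonomous system is invariant under the symmetries used in Step 5. Undoing them joins the pieces into a single regularised solution. The sizes of these symmetries are summable, and so are the lengths of the epochs. The solution therefore has a finite lifetime, at the end of which the units go to infinity.

These solutions fill at least half of the initial box. If one of them passes through a binary collision, then its first collision is a collision singularity of the unregularised system. By (B), this happens only on a null set. Thus a set of positive measure leads to non-collision singularities. The scaling in Section~\ref{sec:setup} completes the proof.
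\end{proof}

\section{Conclusion}

For many bodies, non-collision singularities can have positive probability under pair forces that are exactly Newtonian at short range and uniformly close to Newtonian everywhere. Their improbability, unlike that of collisions, is therefore not a consequence of the local form of the singularity. Any proof for the Newtonian problem with all $n$, including one based on the final cluster decomposition of \cite{DQ,Qu}, must use more about distant bodies than the size and H\"older continuity of the forces between them.

Two further properties are natural candidates. One is rotational symmetry, which our potentials lack. The other is decay of the second derivatives, as assumed in \cite{Kn}. Our gates make changes of relative size one in vanishing time and so require large Hessians. We do not know whether either property alone restores almost sure global existence. The construction also gives a very large $n_0$, and the least number of bodies for which Theorem~\ref{thm:main} holds remains to be found.

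\end{document}
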